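\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pv}{p.v.}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary measures of Brownian particles]{On stationary measures and the Gibbs property for interacting Brownian particles in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu$ be a stationary measure for an infinite system of Brownian particles in $\R^d$ with pair potential $U$. We show that if $d\le2$ and the local moments of $\nu$ are uniformly bounded, then $\nu$ is a canonical Gibbs measure. Neither translation invariance nor finite entropy is assumed, and $U$ may be singular and of infinite range. This is the continuum counterpart of the Holley--Stroock theorem. For translation invariant $\nu$ the conclusion holds in every dimension. Only the stationary Kolmogorov equation is used, which settles a problem left open by Fritz, Roelly and Zessin. The planar result is a case of a growth criterion that is optimal on the scale of iterated logarithms. We also treat Riesz gases and Dyson's model on the line. The proof combines an entropy identity for randomly thinned configurations with a weighted summation over spherical shells.
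\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:1}

Consider infinitely many Brownian particles in $\R^d$ which interact through a pair potential $U$ and feel an external potential $V$:
\begin{equation}\label{E:SDE}
dX_i=-\nabla V(X_i)\,dt-\sum_{j\ne i}\nabla U(X_i-X_j)\,dt+\sqrt2\,d\mathsf B_i .
\end{equation}
Physically, a steady state which is not in thermal equilibrium dissipates free energy, and the loss has to be made up by a supply from infinity. One expects this to be impossible in one and two dimensions, where large spheres are too small to carry the supply. Since the number of particles is conserved, the equilibrium states are the canonical Gibbs measures. The mathematical problem is therefore to decide when every stationary measure of \eqref{E:SDE} is canonical Gibbs.

For lattice systems the question is classical. Holley \cite{Hol} answered it for translation invariant states of stochastic Ising models, and Holley and Stroock \cite{HS77} showed that translation invariance is not needed when $d\le2$. Their theorem was extended to lattice diffusions in \cite{HS81,Fr82,BRW}, and to time-periodic states in \cite{JK}.

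Much less is known in the continuum. Lang \cite{Lang} constructed the equilibrium dynamics \eqref{E:SDE} and identified its \emph{reversible} measures as the canonical Gibbs measures; see also \cite{AKR}. For \emph{stationary} measures, the closest result we know is that of Fritz, Roelly and Zessin \cite{FRZ}. They take $d\le4$ and a smooth superstable potential of finite range, so that the non-equilibrium dynamics of \cite{Fr87} is available. They prove that a translation invariant stationary measure of finite specific entropy is canonical Gibbs. They also point out that, unlike on the lattice, the problem does not appear to be solvable from the stationary Kolmogorov equation alone. The recent entropy theory of continuum birth-and-death dynamics \cite{JKSZ} is likewise restricted to translation invariant measures. Two questions thus remain. Does the Holley--Stroock theorem hold for \eqref{E:SDE}? And does the Kolmogorov equation suffice?

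We answer both questions affirmatively, under a moment condition. In the simplest case, $V=0$ and $U\in C^1_c(\R^d)$, the result reads as follows. Let $\nu$ solve the stationary Kolmogorov equation, and suppose that the numbers $N_Q$ of particles in unit cubes satisfy
\[
\sup_Q\int N_Q^3\,d\nu<\infty .
\]
If $d\le2$, or if $\nu$ is translation invariant, then $\nu$ is canonical Gibbs. There is no restriction on the temperature or the density. The full statements, Theorems~\ref{T:1}--\ref{T:3}, include the Lennard-Jones potential, as well as Riesz and logarithmic potentials on the line.

Let us comment on the method. The obstacle in the continuum is that Brownian particles cross the boundary of a box at an infinite rate, so the entropy of the configuration in a box has no manageable balance equation. We therefore do not restrict the configuration to a box. Instead we keep each particle $y$ independently with a probability $\chi(y)$, where $\chi$ is a smooth cut-off. The flux term in the entropy balance then becomes the product of a current, $\nabla\chi$, and a local chemical potential. The latter is the logarithm of a conditional intensity, and it can be estimated by counting the \emph{discarded} particles (Lemma~\ref{L:chem}).

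The other ingredients have precedents. Bounding the entropy production in a region by its square root on the boundary is the idea of \cite{HS77}. Mollifying a stationary measure and testing its equation with the logarithm of the density is the technique of \cite{BR}. The summation of estimates on disjoint shells, which leads to a divergence criterion, appears in \cite{HS77} and, in dyadic form for Agmon estimates, in \cite{NN}. We carry out this summation with Doob's maximal inequality, which allows interactions of infinite range.

The results are formulated in Section~\ref{S:2}. Section~\ref{S:3} is devoted to the basic weighted estimate, Theorem~\ref{T:5}, and Section~\ref{S:4} contains the proofs of Theorems~\ref{T:1}--\ref{T:4}.

\section{Main results}\label{S:2}

We write $B_r=\{|x|<r\}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The letter $Q$ always denotes a cube $q+[0,1)^d$ with $q\in\Z^d$, and $r_Q=\operatorname{dist}(0,Q)$. Let $\nu$ be a probability measure on the space $\Gamma$ of locally finite sets $\gamma\subset\R^d$. We denote its expectation by $\E$ and put $N_Q=|\gamma\cap Q|$. The Campbell measure $\CC$ and its $L^2$ norms are defined by
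\[
\CC[Z]=\E\sum_{x\in\gamma}Z(x,\gamma),\qquad \|Z\|^2=\CC[|Z|^2],\qquad \|Z\|_A=\|Z\one_{\{x\in A\}}\| .
\]

Throughout the paper, $V\in C^1(\R^d)$ has bounded gradient, and $\sigma(dx)=e^{-V(x)}dx$. The pair potential $U:\R^d\to(-\infty,\infty]$ is even, continuous, finite except possibly at $0$, and $C^1$ on $\{U<\infty\}$. Set $\psi(x)=|U(x)|+(1+|x|)|\nabla U(x)|$ and
\[
W(x,\gamma)=\sum_{y\in\gamma\setminus x}\psi(x-y),\qquad
W_0(x,\gamma)=\sum_{y\in\gamma,\ 0<|y-x|<1}\psi(x-y).
\]
We call $\nu$ \emph{tempered} if $\E N_Q^3+\|W\|_Q<\infty$ for each $Q$, and if almost surely
\[
\sum_{y\in\gamma\setminus B_{r+1}}\ \sup_{z\in B_r}\psi(z-y)<\infty\qquad\text{for all } r .
\]
The drift in \eqref{E:SDE} is
\begin{equation}\label{E:b}
b(x,\gamma)=-\nabla V(x)-\sum_{y\in\gamma\setminus x}\nabla U(x-y).
\end{equation}

Let $\cT$ be the set of smooth $\phi:\R^d\to(0,1]$ such that $1-\phi$ has compact support, and write $\phi^\gamma=\prod_{y\in\gamma}\phi(y)$. We call $\nu$ \emph{stationary} if
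\begin{equation}\label{E:stat}
\CC\bigl[(\Delta\phi(x)+b\cdot\nabla\phi(x))\,\phi^{\gamma\setminus x}\bigr]=0\qquad\text{for all }\phi\in\cT .
\end{equation}
This is the stationary Kolmogorov equation, tested only on the functions $\gamma\mapsto\phi^\gamma$. By It\^o's formula it holds whenever a weak solution of \eqref{E:SDE} has the same tempered law $\nu$ at all times. We never need to know that such a solution exists.

The measure $\nu$ is \emph{canonical Gibbs} if the following holds for all $r>0$ and $k\ge1$. Given $|\gamma\cap B_r|=k$ and $\gamma\setminus B_r=\omega$, the points of $\gamma\cap B_r$, listed in random order, have a density on $B_r^k$ proportional to $e^{-\cH}$, where
\begin{equation}\label{E:H}
\cH(x_1,\dots,x_k)=\sum_iV(x_i)+\sum_{i<j}U(x_i-x_j)+\sum_i\sum_{y\in\omega}U(x_i-y).
\end{equation}

To measure the failure of this property we use \emph{test fields}, that is, finite sums $\Phi(x,\eta)=\sum_i\theta_i(x)\phi_i^\eta$ with $\theta_i\in C_c^\infty(\R^d;\R^d)$ and $\phi_i\in\cT$. Unless stated otherwise they are evaluated at $\eta=\gamma\setminus x$. Put
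\[
\cA(\Phi)=\CC[\dv_x\Phi+b\cdot\Phi].
\]
We say that $\Phi$ is localized in $B_n$ if all $\theta_i$ and $1-\phi_i$ are supported in $B_n$. Let $I(n)\in[0,\infty]$ be the best constant in
\[
\cA(\Phi)^2\le I(n)\|\Phi\|^2,\qquad \Phi\text{ localized in }B_n .
\]
Thus $I(n)$ is a relative Fisher information, the entropy production seen in $B_n$.

The size of $\nu$ is described by
\[
m_0(Q)=\sigma(Q)+\sigma(Q)^{-1/2}\,\E N_Q^{3/2},\qquad m(Q)=m_0(Q)+\|W\|_Q^2,
\]
and by the growth function $M(R)=\sum_{r_Q<R}m(Q)$.

\medskip
\textbf{Condition (D).} \textit{A tempered measure satisfies condition {\em(D)} if}
\[
\sum_{k=1}^\infty\frac{4^k}{M(2^k)}=\infty .
\]

Our general criterion is the following.

\begin{theorem}\label{T:1}
Let $d\ge1$, and let $\nu$ be tempered and stationary. Then
\begin{equation}\label{E:In}
I(n)\le K\,n^{-2}M(2n+d+1),\qquad n=1,2,\dots,
\end{equation}
where $K$ depends only on $d$ and $\sup|\nabla V|$. If $\nu$ satisfies condition {\em(D)}, then $\nu$ is canonical Gibbs.
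\end{theorem}

The first application answers the two questions of the Introduction.

\begin{theorem}\label{T:2}
Let $V$ be bounded, and let $\psi(x)=O(|x|^{-d-\delta})$ at infinity for some $\delta>0$. Assume that
\begin{equation}\label{E:mom}
\sup_Q\bigl(\E N_Q^3+\|W_0\|_Q\bigr)<\infty,
\end{equation}
and that one of the following holds:
\begin{enumerate}
\item[(a)] $d\le2$;
\item[(b)] $V=0$, and $\nu$ is invariant under a lattice of translations of rank $d$.
\end{enumerate}
Then $\nu$ is stationary if and only if it is canonical Gibbs.
\end{theorem}

If $U\in C^1(\R^d)$, the bound on $W_0$ in \eqref{E:mom} follows from the bound on $\E N_Q^3$. If $U$ is moreover superstable and $V=0$, the tempered Gibbs states of Ruelle \cite{Rue} satisfy \eqref{E:mom} at every activity.

Next we consider potentials on the line which are not integrable at infinity. Let $d=1$, $V=0$, $\beta>0$, and
\begin{equation}\label{E:Riesz}
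U(x)=\beta|x|^{-s}\quad(0<s\le1),\qquad U(x)=-\beta\log|x|\quad(s=0).
\end{equation}
For $s=0$, \eqref{E:SDE} is Dyson's model; see \cite{Osa,Tsai,AL} for its construction. The sums over $y$ in \eqref{E:b} and \eqref{E:H} are now understood as limits of sums over $|y|<R$, with $U(x_i-y)-U(y)$ in place of $U(x_i-y)$ in \eqref{E:H}.

\begin{theorem}\label{T:3}
In the setting \eqref{E:Riesz}, assume \eqref{E:mom}. Assume also that there are $\rho\ge0$, $\kappa<s+\frac12$ and $K<\infty$ such that
\begin{equation}\label{E:disc}
\E\,\bigl||\gamma\cap\Lambda|-\rho|\Lambda|\bigr|^3\le K(1+|\Lambda|)^{3\kappa}
\end{equation}
for all bounded intervals $\Lambda$. Then the above limits exist almost surely, and $\nu$ is stationary if and only if it is canonical Gibbs. If $\nu$ is stationary and $s=0$, $\beta=2$, $\rho=1$, then $\nu$ is the sine process.
\end{theorem}

For $s>\frac12$, \eqref{E:disc} follows from \eqref{E:mom} with $\kappa=1$. For $s=0$, the bound on $W_0$ is appropriate only when $\beta>1$, since two particles at distance $r$ have Gibbs weight $r^\beta$. The Gibbs equations for $s=0$ and general $\beta$, and their uniqueness, are studied in \cite{DHLM,Ass}.

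We turn to optimality. Write $\log_1=\log$ and $\log_l=\log\circ\log_{l-1}$. Condition (D) holds as soon as $M(R)=O(R^2\log_1R\cdots\log_lR)$ for some $l$. No exponent in this bound can be increased, even for independent particles.

\begin{theorem}\label{T:4}
Let $U=0$. In each of the following cases there are a smooth $V$ with bounded gradient and a tempered stationary measure which is not canonical Gibbs and satisfies the stated bound:
\begin{enumerate}
\item[(a)] $d\ge1$, $l\ge1$, $\delta>0$, and $M(R)=O\bigl(R^2\log_1R\cdots\log_{l-1}R\,(\log_lR)^{1+\delta}\bigr)$;
\item[(b)] $d\ge3$ and $\sup_Q\bigl(m(Q)+\E N_Q^3\bigr)<\infty$.
\end{enumerate}
\end{theorem}

We close this section with two comments on scope. First, the external potentials in Theorem~\ref{T:4} are unbounded. We do not decide whether Theorem~\ref{T:2}(a) can fail for $d\ge3$ and $V=0$. Second, Theorem~\ref{T:2} dispenses with the assumptions of \cite{FRZ} on range, regularity at the origin, superstability and entropy, with the restriction $d\le4$, and, for $d\le2$, with translation invariance. In their place it requires \eqref{E:mom}, and we do not claim that this follows from finite specific entropy.

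\section{Entropy-type estimates}\label{S:3}

In this section $b$ may be any measurable drift, and $U$ and $V$ serve only to build test functions. We assume \eqref{E:stat} and
\begin{equation}\label{E:loc}
\E N_Q^3+\|b\|_Q+\|W_0\|_Q<\infty\qquad\text{for every }Q .
\end{equation}
Constants $K$ depend only on $d$ and $\sup|\nabla V|$. We fix smooth truncations $\tau_k:\R\to\R$ such that $\tau_k(t)=t$ for $|t|\le k$, $0\le\tau_k'\le1$, and $\tau_k'$ has compact support. We also fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

For integers $j\ge1$ let $A_j=\{j<|z|<j+1\}$. Define $\chi_j=1$ on $\overline{B_j}$, $\chi_j=0$ outside $B_{j+1}$, and
\[
\chi_j(z)=\bigl(1+e^{\frac1{1-t}-\frac1t}\bigr)^{-1},\qquad t=|z|-j,\quad z\in A_j .
\]
Then $\chi_j$ is smooth, $\chi_j\le\chi_{j+1}$, and
\begin{equation}\label{E:chi}
|\nabla\chi_j|\le K\bigl(\chi_j(1-\chi_j)\bigr)^{3/4}.
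\end{equation}
Let $p$ be the probability density on $B_1$ proportional to $e^{-1/(1-|z|^2)}$, and put $p_\eps=\eps^{-d}p(\cdot/\eps)$. Attach to each $y\in\gamma$ two marks, all independent: $\xi_y$ with density $p$, and $t_y$ uniform on $(0,1)$. From now on $\E$ and $\CC$ include the average over the marks. For $0\le\eps<1$ put
\[
y^\eps=y+\eps\xi_y,\qquad X=x^\eps,\qquad
\eta_j^\eps=\{y^\eps:\ y\in\gamma\setminus x,\ t_y<\chi_j(y^\eps)\}.
\]
Given arbitrary functions $V_j\in C^1(\R^d)$, define
\[
F^\eps=b(x,\gamma)+\nabla V(X),\qquad h_j^\eps=V_j(X)+\sum_{y\in\eta_j^\eps}U(X-y),
\]
\[
u_j^\eps=F^\eps+\nabla V_j(X)+\sum_{y\in\eta_j^\eps}\nabla U(X-y).
\]
So $u_j^\eps$ is the part of the force that the thinned configuration does not account for. For $\eps>0$ we introduce the current and its conditional expectations,
\[
J=\eps^{-1}(\nabla\log p)(\xi_x)-b(x,\gamma),\qquad v_j=\CC[J\,|\,X,\eta_j^\eps],\qquad Y_j=\chi_j(X)^{1/2}|v_j| .
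\]
These make sense because each set $\{|X|<r\}$ has finite $\CC$-measure and $J$ is square integrable on it. Finally, let
\[
\mu_j=\sum_{|r_Q-j|\le d+1}m_0(Q).
\]

\begin{prop}\label{P:shell}
Let $U\in C^1(\R^d)$ and $0<\eps<1$. Then for every $j\ge1$
\[
\|Y_j\|^2\le2\,\CC\bigl[Y_j|u_j^\eps|\bigr]+K\,\|Y_j\one_{A_j}(X)\|\,R_j,
\]
where $R_j=\|(|F^\eps|+|h_j^\eps|)\one_{A_j}(X)\|+\mu_j^{1/2}$.
\end{prop}

Until the proposition is proved we fix $j$ and $\eps$, drop them from $\chi,A,\eta,F,h,u,v,Y$, and set $D=B_{j+1}$. A function of finite configurations in $D$ is identified with a sequence of symmetric functions on $D^k$, $k\ge0$. The first lemma transfers \eqref{E:stat} to such functions.

\begin{lemma}\label{L:weak}
Let $g$ be bounded and $C^1$ on every $D^k$, and suppose that $\chi(X)\nabla_Xg(\eta\cup X)\in L^2(\CC)$. Then
\begin{equation}\label{E:weak}
\CC\Bigl[v\cdot\Bigl(\chi(X)\nabla_Xg(\eta\cup X)+\nabla\chi(X)\bigl(g(\eta\cup X)-g(\eta)\bigr)\Bigr)\Bigr]=0,
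\end{equation}
where the integrand is zero for $X\notin D$.
\end{lemma}

\begin{proof}
Let $\varphi:\R^d\to(0,1]$ be smooth, and put $\Psi=\chi(\varphi-1)$ and $\phi=1+p_\eps*\Psi\in\cT$. Given $(x,\gamma)$, the variables $\xi_x$ and $\eta$ are independent. The means of $\varphi^\eta$, $\nabla\Psi(X)$ and $\Delta\Psi(X)$ are $\phi^{\gamma\setminus x}$, $\nabla\phi(x)$ and $\Delta\phi(x)$. Hence \eqref{E:stat} and an integration by parts in $\xi_x$ give
\[
0=\CC\bigl[(\Delta\Psi(X)+b\cdot\nabla\Psi(X))\varphi^\eta\bigr]
=-\CC\bigl[J\cdot\nabla\Psi(X)\varphi^\eta\bigr]=-\CC\bigl[v\cdot\nabla\Psi(X)\varphi^\eta\bigr].
\]
This is \eqref{E:weak} for $g(\eta)=\varphi^\eta$.

Replace $\varphi$ by $r\varphi$, $0<r<1$, and compare coefficients in the resulting power series. We obtain \eqref{E:weak} for $g(\eta)=\varphi^\eta\one_{\{|\eta|=k\}}$. For fixed $k$ the left-hand side is a homogeneous polynomial in $\varphi|_{\overline D}$, so it vanishes for all smooth $\varphi$. By polarization \eqref{E:weak} holds for symmetric polynomials on $D^k$, and by approximation for all symmetric functions in $C_c^1(D^k)$.

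For general $g$, apply this to $g(\eta)\one_{\{|\eta|\le i\}}\prod_{y\in\eta}\vartheta(i\chi(y))$. Since $\chi|\nabla[\vartheta(i\chi)]|\le K$, we may let $i\to\infty$ by dominated convergence.
\end{proof}

We next compute the law of the thinned configuration $\zeta=\{y^\eps:y\in\gamma,\ t_y<\chi(y^\eps)\}$. Let $\Pi$ be the measure equal to $(\chi\sigma)^{\otimes k}/k!$ on $D^k$. For $z_1,\dots,z_k\in D$ put
\[
f(z_1,\dots,z_k)=e^{\sum_iV(z_i)}\,\E\sum_{y_1,\dots,y_k}\ (1-p_\eps*\chi)^{\gamma\setminus\{y_1,\dots,y_k\}}\prod_{i=1}^kp_\eps(z_i-y_i),
\]
the sum being over ordered $k$-tuples of distinct points of $\gamma$. Suppose that the $z_i$ range over a compact subset of $D$. On its closed $\eps$-neighborhood we have $p_\eps*\chi\ge c>0$. If this neighborhood contains $N$ points of $\gamma$, then the sum and each of its $z$-derivatives are $O(N^ke^{-c(N-k)})$, hence bounded uniformly in $\gamma$. Therefore $f$ is $C^1$ on $D^k$. Summing over the possible sets of retained points, we find for $\Psi\ge0$
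\begin{align}
\E\,\Psi(\zeta)&=\int\Psi f\,d\Pi,\label{E:law1}\\
\CC[\one_D(X)\Psi(X,\eta)]&=\int\!\!\int_D\Psi(z,\eta)f(\eta\cup z)\,\sigma(dz)\,\Pi(d\eta).\label{E:law2}
\end{align}

Define
\[
w(z,\eta)=\nabla_z\log f(\eta\cup z),\qquad \lambda(z,\eta)=\frac{f(\eta\cup z)}{f(\eta)} .
\]
Under $\CC$, these functions and $\chi$ are evaluated at $z=X$. In the computation leading to \eqref{E:law2}, an extra factor $\eps^{-1}(\nabla\log p)(\xi_x)$ replaces $p_\eps(z-x)$ by its gradient. The conditional expectation of this factor is therefore $w-\nabla V(X)$, and so
\begin{equation}\label{E:vw}
w=v+\CC[F\,|\,X,\eta]\qquad\text{on }\{X\in D\}.
\end{equation}
In particular $w\one_D(X)\in L^2(\CC)$. The function $\log\lambda$ is the entropic part of the chemical potential, and the next lemma controls it.

\begin{lemma}\label{L:chem}
We have $0<\lambda<\infty$ $\CC$-almost everywhere on $\{X\in A\}$, and
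\[
\CC\Bigl[\one_A(X)\frac{|\nabla\chi|^2}{\chi}\log^2\lambda\Bigr]\le\frac14\,\CC\bigl[\one_A(X)\chi|w|^2\bigr]+K\mu_j .
\]
\end{lemma}

\begin{proof}
Fix a cube $Q$ meeting $A$, and let $N_Q^\eps$ be the number of $y\in\gamma$ with $y^\eps\in Q$. The particle $x$ is discarded with probability $1-\chi(X)$, and in that case $\zeta=\eta$. So \eqref{E:law2} gives, for $\Psi\ge0$,
\[
\int\Psi(\eta)\int_{Q\cap A}(1-\chi(z))f(\eta\cup z)\,\sigma(dz)\,\Pi(d\eta)\le\E\bigl[N_Q^\eps\Psi(\zeta)\bigr].
\]
Take $\Psi=\one_{\{f=0\}}$. By \eqref{E:law1} the right-hand side vanishes, so $f(\eta)>0$ almost everywhere on $\{X\in A\}$. On this set the law of $(X,\eta)$ is thus $\lambda\,d\sigma\,f\,d\Pi$, which proves the first assertion. For general $\Psi$ we get
\begin{equation}\label{E:int}
\int_{Q\cap A}(1-\chi(z))\lambda(z,\zeta)\,\sigma(dz)\le\E[N_Q^\eps\,|\,\zeta].
\end{equation}

Put $a=\chi(1-\chi)$, and let $\ell=a\lambda$ on $A$ and $\ell=0$ elsewhere. For $f\Pi$-almost every $\eta$ the quantities
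\[
\Lambda=\int_{Q\cap A}\lambda\,dz,\qquad L=\int_Q\ell\,dz\le\Lambda,\qquad G=\int_{Q\cap A}\chi|w|^2\lambda\,dz
\]
are finite. Fix such an $\eta$. By \eqref{E:chi}, $|\nabla a|^2\le Ka$. Hence the squared gradient of $\vartheta(ia)\sqrt\ell$ is at most $K(1+\chi|w|^2)\lambda\one_A$, uniformly in $i$. It follows that $\|\sqrt\ell\|_{H^1(Q)}^2\le K(\Lambda+G)$. We may assume $L>0$, as otherwise \eqref{E:cube} below is trivial. Since $\log_+^4t\le Kt^{2/d}$, the Gagliardo--Nirenberg inequality
\[
\int_Q|\varphi|^{2+4/d}\le K\|\varphi\|^2_{H^1(Q)}\|\varphi\|_{L^2(Q)}^{4/d}
\]
yields $\int_Q\ell\log_+^4(\ell/L)\,dz\le K(\Lambda+G)$. Now
\[
|\log\lambda|\le\log_+(1/\lambda)+\log(1/a)+\log_+L+\log_+(\ell/L).
\]
The functions $\lambda\log_+^2(1/\lambda)$ and $\sqrt a\log^2a$ are bounded. For the last two terms we write $\sqrt a\,\lambda=\sqrt\lambda\sqrt\ell$ and use the Cauchy--Schwarz inequality. As $L\log_+^4L\le KL^{3/2}$, we obtain for any $\delta>0$
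\begin{equation}\label{E:cube}
\begin{aligned}
\int_{Q\cap A}\sqrt a\,\lambda\log^2\lambda\,dz
&\le K\bigl(1+\Lambda+\Lambda^{1/2}(L^{3/2}+\Lambda+G)^{1/2}\bigr)\\
&\le\delta G+K_\delta(1+\Lambda+L^{3/2}).
\end{aligned}
\end{equation}

Multiply by $\sigma(Q)$ and integrate against $f\,d\Pi$. On $Q$ the density $e^{-V}$ is comparable to $\sigma(Q)$, so \eqref{E:int} implies $\sigma(Q)L\le K\,\E[N_Q^\eps|\zeta]$. Also $|\nabla\chi|^2/\chi\le K\sqrt a$. With Jensen's inequality we arrive at
\begin{align*}
\CC\Bigl[\one_{Q\cap A}(X)\frac{|\nabla\chi|^2}{\chi}\log^2\lambda\Bigr]
&\le K\delta\,\CC\bigl[\one_{Q\cap A}(X)\chi|w|^2\bigr]\\
&\quad+K_\delta\bigl(\sigma(Q)+\E N_Q^\eps+\sigma(Q)^{-1/2}\E(N_Q^\eps)^{3/2}\bigr).
\end{align*}
By Young's inequality, $\E N_Q^\eps$ is at most the sum of the other two terms in the bracket. Furthermore $N_Q^\eps\le\sum N_{Q'}$, where $Q'$ runs over $Q$ and its $3^d-1$ neighbors. These cubes have comparable $\sigma$-measures and satisfy $|r_{Q'}-j|\le d+1$. It remains to choose $\delta$ with $K\delta=\frac14$ and to sum over $Q$.
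\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:shell}]
Let $H(\eta)=\sum_{y\in\eta}V_j(y)+\sum_{\{y,y'\}\subset\eta}U(y-y')$. Then
\[
H(\eta\cup X)-H(\eta)=h,\qquad \nabla_XH(\eta\cup X)=u-F .
\]
On $\{X\in D\}$ both are bounded by a multiple of $1+|\eta|$, so they are square integrable by \eqref{E:loc}.

Apply Lemma~\ref{L:weak} to $g=\tau_k(\log f)+\tau_k(H)$, which is bounded and $C^1$. The increments of $g$ are at most $|\log\lambda|+|h|$, and its gradient is at most $|w|+|u-F|$. By Lemma~\ref{L:chem} we may let $k\to\infty$, and we get
\[
\CC\bigl[\chi\,v\cdot(w+u-F)\bigr]+\CC\bigl[v\cdot\nabla\chi\,(\log\lambda+h)\bigr]=0 .
\]
Since $\chi v$ is a function of $(X,\eta)$, \eqref{E:vw} turns this into the identity
\begin{equation}\label{E:id}
\|Y\|^2=-\CC[\chi\,v\cdot u]-\CC\bigl[v\cdot\nabla\chi\,(\log\lambda+h)\bigr].
\end{equation}
By the Cauchy--Schwarz inequality and Lemma~\ref{L:chem}, the last term is at most
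\[
\|Y\one_A(X)\|\Bigl(\tfrac12\|\sqrt\chi\,w\one_A(X)\|+K\mu_j^{1/2}+K\|h\one_A(X)\|\Bigr)
\]
in absolute value. By \eqref{E:vw}, $\|\sqrt\chi\,w\one_A(X)\|\le\|Y\|+\|F\one_A(X)\|$. Moving $\frac12\|Y\|^2$ to the left-hand side of \eqref{E:id} finishes the proof.
\end{proof}

We now add up the shells and remove the mollification. From here on $\eta_j,F,h_j,u_j$ denote the quantities with $\eps=0$.

\begin{theorem}\label{T:5}
Assume \eqref{E:stat} and \eqref{E:loc}, with $U$ possibly singular. Let $c_j\ge0$, $j\ge1$, be a finitely supported sequence. Then for every $n\ge1$
\begin{equation}\label{E:main}
\begin{aligned}
\Bigl(\sum_{j\ge n}c_j\Bigr)^2I(n)&\le K\Bigl\|\sum_jc_j\one_{\{|x|\le j+1\}}|u_j|\Bigr\|^2\\
&\quad+K\sum_jc_j^2\bigl(\|F\|_{\overline{A_j}}^2+\|h_j\|_{\overline{A_j}}^2+\mu_j\bigr).
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
We may assume $U\in C^1(\R^d)$. Indeed, in general we replace $U$ by $\tau_k(U)$, leave $b$ unchanged, and let $k\to\infty$ in \eqref{E:main} by dominated convergence, using \eqref{E:loc}.

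Fix $0<\eps<1$. Given $(x,\gamma)$ and the displacements, $\eta_j^\eps$ depends only on the marks $t_y$ with $y^\eps\in A_j$. The sets $\eta_1^\eps,\dots,\eta_{j-1}^\eps$ are obtained from $\eta_j^\eps\cap B_j$ by means of the marks of the points in $B_j$. Hence their conditional law given $(J,X,\eta_j^\eps)$ depends only on $\eta_j^\eps$, and
\[
v_j=\CC[J\,|\,X,\eta_1^\eps,\dots,\eta_j^\eps].
\]
So $(v_j)$ is a martingale on each set $\{|X|<r\}$. As $\chi_j(X)$ increases with $j$, $(Y_j)$ is a nonnegative submartingale.

Put $T_j=\sum_{i\ge j}c_i$, $\delta_j=T_j^2-T_{j+1}^2\le2T_jc_j$ and $Y^*=\max_jT_jY_j$. For every $i$,
\[
T_i^2Y_i^2=\sum_{j\ge i}\delta_jY_i^2\le\sum_j\delta_j\max_{k\le j}Y_k^2 .
\]
By Doob's inequality and Proposition~\ref{P:shell},
\[
\|Y^*\|^2\le4\sum_j\delta_j\|Y_j\|^2
\le K\,\CC\Bigl[Y^*\sum_jc_j\one_{\{|X|<j+1\}}|u_j^\eps|\Bigr]+K\sum_jc_jR_j\|Y^*\one_{A_j}(X)\| .
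\]
The shells $A_j$ are disjoint and $\|Y^*\|<\infty$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:epsbd}
T_n^2\|Y_n\|^2\le\|Y^*\|^2\le K\Bigl\|\sum_jc_j\one_{\{|X|<j+1\}}|u_j^\eps|\Bigr\|^2+K\sum_jc_j^2R_j^2 .
\end{equation}
If $\Phi$ is localized in $B_n$, an integration by parts in $\xi_x$ shows that
\begin{equation}\label{E:dual}
\bigl|\CC\bigl[(\dv\Phi)(X,\eta_n^\eps)+b\cdot\Phi(X,\eta_n^\eps)\bigr]\bigr|
=\bigl|\CC\bigl[v_n\cdot\Phi(X,\eta_n^\eps)\bigr]\bigr|\le\|Y_n\|\,\|\Phi(X,\eta_n^\eps)\| .
\end{equation}

Now let $\eps\to0$. Almost everywhere $t_y\ne\chi_j(y)$ for all $y$ and $j$, so $\eta_j^\eps=\{y^\eps:y\in\eta_j\}$ for small $\eps$. Hence $F^\eps,h_j^\eps,u_j^\eps$ converge to $F,h_j,u_j$. On $\{|x|<j+2\}$ they are bounded by a multiple of $|b|+|\gamma\cap B_{j+2}|$, which is square integrable there. By Fatou's lemma, the upper limit of the right-hand side of \eqref{E:epsbd} is bounded by the right-hand side of \eqref{E:main}. In \eqref{E:dual}, the left-hand side tends to $|\cA(\Phi)|$ and the last factor tends to $\|\Phi\|$. This proves \eqref{E:main}.
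\end{proof}

\section{Proofs of the main theorems}\label{S:4}

We return to the drift \eqref{E:b}. To pass from $I(n)=0$ to the Gibbs property we use the characterization of canonical Gibbs measures by integration by parts, which goes back to \cite{Lang,AKR}. We include a proof that fits our hypotheses.

\begin{lemma}\label{L:Gibbs}
A tempered measure is canonical Gibbs if and only if $\cA(\Phi)=0$ for all test fields $\Phi$. In that case it is stationary.
\end{lemma}

\begin{proof}
Suppose that $\cA\equiv0$. The functions $\gamma\mapsto\phi^\gamma$, $\phi\in\cT$, form a multiplicative class that contains $1$ and generates the $\sigma$-field of $\Gamma$. Hence
\begin{equation}\label{E:ibp}
\CC\bigl[(\dv\theta(x)+b\cdot\theta(x))\,\Psi(\gamma\setminus x)\bigr]=0
\end{equation}
for all $\theta\in C_c^\infty(\R^d;\R^d)$ and all bounded measurable $\Psi$.

Let $\nu_{k,\omega}$ be the symmetric conditional law on $B_r^k$ from the definition of the Gibbs property. Take $\theta$ supported in $B_r$. Take $\Psi$ to be a bounded function of the configuration outside $B_r$, times a symmetrized product of $k-1$ test functions of the points inside. With countably many such choices of $\theta$ and of the test functions, and by symmetry, \eqref{E:ibp} shows that for almost every $\omega$
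\[
\nabla\nu_{k,\omega}=-(\nabla\cH)\,\nu_{k,\omega}
\]
as distributions on $B_r^k$. The function $\cH$ is $C^1$ on the open set $O=\{\cH<\infty\}$, and $O$ carries $\nu_{k,\omega}$ because the points of $\gamma$ are distinct. So $e^{\cH}\nu_{k,\omega}$ is a multiple of Lebesgue measure on each component of $O$. The set $O$ is connected unless $d=1$ and $U(0)=\infty$. In that case permutations of the coordinates act transitively on the components, so the multiples agree. Thus $\nu$ is canonical Gibbs.

Conversely, let $\nu$ be canonical Gibbs. The function $e^{-\cH}$ is continuous on $B_r^k$, is $C^1$ on $O$, and vanishes off $O$. For almost every $\omega$ its gradient is integrable on $O$, because $b$ is locally $\CC$-integrable. Approximating by $(e^{-\cH}-t)_+$ with $t\downarrow0$, we see that $e^{-\cH}\in W^{1,1}(B_r^k)$. Integration by parts in $x_1$ then gives \eqref{E:ibp}. Finally, \eqref{E:stat} is the case $\theta=\nabla\phi$, $\Psi(\gamma)=\phi^\gamma$ of \eqref{E:ibp}.
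\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
We apply Theorem~\ref{T:5} with $V_j=0$. Then $|F|\le W$ and $|h_j|\le W$. Since $\eta_j$ contains all points of $\gamma\setminus x$ in $\overline{B_j}$,
\[
|u_j|\le\sum_{y\in\gamma\setminus x,\ |y|>j}|\nabla U(x-y)| .
\]
Let $c:[0,\infty)\to[0,\infty)$ be nonincreasing with bounded support, and put $c_j=c(j+d+1)$. If $x\in Q$ and $|x|\le j+1$, or if $Q$ contributes to $\mu_j$, then $c_j\le c(r_Q)$. At most $|x-y|+2$ integers satisfy $|x|-1\le j<|y|$. Therefore
\[
\sum_jc_j\one_{\{|x|\le j+1\}}|u_j|\le2c(r_Q)W\qquad\text{for }x\in Q .
\]
Each point lies in at most two of the sets $\overline{A_j}$, and each cube contributes to at most $2d+3$ of the $\mu_j$. So \eqref{E:main} gives
\begin{equation}\label{E:weighted}
\Bigl(\int_{n+d+1}^\infty c(r)\,dr\Bigr)^2I(n)\le K\sum_Qc(r_Q)^2m(Q).
\end{equation}
The choice $c=\one_{[0,2n+d+1)}$ proves \eqref{E:In}.

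Now assume (D). Fix $k_0$ with $2^{k_0-1}\ge n+d+1$, and for $l>k_0$ define
\[
c(r)^2=\sum_{k=k_0}^l\frac{4^k}{M(2^k)^2}\one_{[0,2^k)}(r),\qquad \Sigma_l=\sum_{k=k_0}^l\frac{4^k}{M(2^k)} .
\]
The sum on the right-hand side of \eqref{E:weighted} equals $\Sigma_l$. Since $c\ge2^k/M(2^k)$ on $[2^{k-1},2^k)$, the integral on the left is at least $\Sigma_l/2$. Hence $I(n)\le4K/\Sigma_l$, which tends to $0$ as $l\to\infty$. So $I(n)=0$ for all $n$, and Lemma~\ref{L:Gibbs} applies.
\end{proof}

In the remaining proofs, constants may also depend on the potentials and on $\nu$. We shall use H\"older's inequality in the form
\begin{equation}\label{E:Holder}
\|Z\|_Q\le(\E N_Q^3)^{1/6}(\E|Z|^3)^{1/3}\qquad\text{for }Z=Z(\gamma).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:2}]
For $x\in Q$ we have $W\le W_0+K\sum_{Q'}\langle q-q'\rangle^{-d-\delta}N_{Q'}$. By \eqref{E:mom} and \eqref{E:Holder}, $\sup_Qm(Q)<\infty$. The series in the definition of temperedness has finite mean, so $\nu$ is tempered, and $M(R)=O(R^d)$. If $\nu$ is canonical Gibbs, it is stationary by Lemma~\ref{L:Gibbs}.

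Let $\nu$ be stationary. In case (a), condition (D) holds and Theorem~\ref{T:1} applies. In case (b), \eqref{E:In} gives $I(n)=O(n^{d-2})$. Let $\Phi$ be localized in $B_r$. Let $\Phi_n$ be the sum of $k_n\asymp n^d$ lattice translates of $\Phi$, localized in disjoint balls inside $B_n$. Then $\cA(\Phi_n)=k_n\cA(\Phi)$ and $\|\Phi_n\|^2=k_n\|\Phi\|^2$, whence
\[
\cA(\Phi)^2\le k_n^{-1}I(n)\|\Phi\|^2=O(n^{-2}).
\]
So $\cA\equiv0$, and $\nu$ is canonical Gibbs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
Increasing $\kappa$ if necessary, we may assume that $\alpha=\kappa-s\in(0,\frac12)$. Write $U=U_0+U_1$, where $U_1$ is smooth and even and $U_0$ is supported in $(-1,1)$. Then
\[
|U_1(z)|\le K\langle z\rangle^{-s}\log(2+|z|),\qquad |U_1'(z)|\le K\langle z\rangle^{-s-1},\qquad |U_1''(z)|\le K\langle z\rangle^{-s-2}.
\]
Let $\gamma^\circ=\sum_{y\in\gamma}\delta_y-\rho\,dy$, and let $S_q$ be the distribution function of $\gamma^\circ$ normalized by $S_q(q)=0$. By \eqref{E:disc}, $S_q(y)$ and its left limit have $L^3(\nu)$ norm at most $K\langle y-q\rangle^\kappa$.

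The series $\sum_{k\ne0}|k|^{-3(s+1)}\E|S_0(k)|^3$ converges, and $S_0(y)+\rho y$ is monotone. Hence almost surely $S_0(y)=o(|y|^{s+1})$ as $|y|\to\infty$. Also $\int\langle y\rangle^{-s-2}|S_0(y)|\,dy$ has finite mean. Integration by parts now shows that $\int_{|y|<R}U_1'(x-y)\gamma^\circ(dy)$ converges almost surely as $R\to\infty$, locally uniformly in $x$. The contribution of $\rho\,dy$ tends to zero, because $U_1(x+R)-U_1(x-R)\to0$. Therefore $b$ and $\cH$ are well defined, and $\cH$ is $C^1$ off the diagonals, with $\partial_i\cH=-b(x_i,\gamma)$. Apart from the local integrability of $b$, which follows from \eqref{E:three} below, this is all that the proof of Lemma~\ref{L:Gibbs} uses. So that lemma remains valid, and we only have to show that stationarity implies $I(n)=0$.

We apply Theorem~\ref{T:5} with the neutralizing backgrounds
\[
V_j(z)=-\rho\int_{-j}^jU_1(z-y)\,dy .
\]
The contributions of $U_0$ to $F$, $h_j$ and $u_j$ are bounded by $KW_0$, and its contribution to $u_j$ vanishes for $|x|\le j-1$. Since $U_1'(0)=0$, the contributions of $U_1$ are, respectively,
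\begin{gather*}
-\pv\int U_1'(x-y)\,\gamma^\circ(dy),\\
\int_{[-j,j]}U_1(x-y)\,\gamma^\circ(dy)-U_1(0)\one_{\{|x|\le j\}}+\sum_{y\in\eta_j\cap A_j}U_1(x-y),\\
-\pv\int_{|y|>j}U_1'(x-y)\,\gamma^\circ(dy)+\sum_{y\in\eta_j\cap A_j}U_1'(x-y).
\end{gather*}
Let $Q=[q,q+1)$ meet $[-j-1,j+1]$, and put $t=1+\bigl||q|-j\bigr|$. We integrate by parts against $S_q$, take the supremum over $x\in Q$, and use \eqref{E:Holder} and Minkowski's inequality. For the third expression this gives the bound
\[
K\Bigl(\sum_\pm\langle q\pm j\rangle^{\alpha-1}+\int_{|y|>j}\langle q-y\rangle^{\alpha-2}dy+t^{-s-1}\Bigr)\le Kt^{\alpha-1}.
\]
For the first it gives $K\int\langle q-y\rangle^{\alpha-2}dy$. For the second it gives $Kj^\alpha\log(1+j)+K\int_{-j}^j\langle q-y\rangle^{\alpha-1}dy$. Altogether,
\begin{equation}\label{E:three}
\|F\|_Q\le K,\qquad\|h_j\|_Q\le Kj^\alpha\log(1+j),\qquad\|u_j\|_Q\le Kt^{\alpha-1}.
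\end{equation}

Take $c_j=1/R$ for $1\le j\le R$, and $c_j=0$ otherwise. By \eqref{E:three}, the function in the first norm of \eqref{E:main} has $\|\cdot\|_Q$-norm at most $KR^{\alpha-1}$, and it vanishes outside $O(R)$ cubes. Since $\mu_j\le K$, we obtain for $R>n$
\[
(1-n/R)^2I(n)\le KR^{2\alpha-1}\log^2R .
\]
As $\alpha<\frac12$, letting $R\to\infty$ gives $I(n)=0$.

Finally, let $s=0$, $\beta=2$ and $\rho=1$. By the Gibbs property, $\gamma$ has no fixed atoms. Moreover, given $\gamma\setminus B_r$ and $|\gamma\cap B_r|$, the points in $B_r$ form the orthogonal polynomial ensemble with weight $\pv\prod_{y\in\gamma,\,|y|>r}(1-x/y)^2$. Enumerate $\gamma$ increasingly as $(y_k)_{k\in\Z}$, with $y_{-1}<0\le y_0$. Kuijlaars and Mi\~na-D\'{\i}az \cite[Theorem 1.3]{KM} prove the following: if $y_k/k\to1$ as $k\to\pm\infty$ and $\sum1/y_k$ converges in principal value, then the correlation kernel of this ensemble converges, locally uniformly as $r\to\infty$, to $\frac{\sin\pi(x-y)}{\pi(x-y)}$. Both hypotheses hold almost surely, by the properties of $S_0$ established above. So for $\phi\in\cT$ the conditional expectation of $\phi^\gamma$, which is a Fredholm determinant, converges almost surely to the mean of $\phi^\gamma$ under the sine process. By bounded convergence $\E\phi^\gamma$ equals this mean, and $\nu$ is the sine process.
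\end{proof}

It remains to construct the counterexamples.

\begin{proof}[Proof of Theorem~\ref{T:4}]
Suppose that $g\ge1$ is a bounded, nonconstant, smooth solution of $\dv(e^{-V}\nabla g)=0$. Let $\nu$ be the Poisson process with intensity $g\,d\sigma$. By Mecke's formula, for $\Phi(x,\eta)=\theta(x)\phi^\eta$,
\[
\cA(\Phi)=-\E[\phi^\gamma]\int\theta\cdot\nabla g\,d\sigma .
\]
This vanishes for $\theta=\nabla\phi$, but not for all $\theta$. So $\nu$ is tempered and stationary, and by Lemma~\ref{L:Gibbs} it is not canonical Gibbs. Moreover $m(Q)\le K(\sigma(Q)+\sigma(Q)^{1/2})$. We have to find suitable $V$ and $g$. Write $x=(x_1,x')$.

For (a), let $\Theta\ge1$ be smooth and even, with $\Theta(t)=t\log_1t\cdots\log_{l-1}t\,(\log_lt)^{1+\delta}$ for large $t$. Take
\[
e^{-V(x)}=\Theta(x_1)e^{-\langle x'\rangle},\qquad g(x)=1+\int_{-\infty}^{x_1}\frac{dt}{\Theta(t)} .
\]
Then $g$ has the required properties, and $M(R)=O(R\,\Theta(R))$.

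For (b), take $e^{-V(x)}=(\langle x_1\rangle/\langle x\rangle)^d\le1$. Let $g_0$ be a smooth monotone function of $x_1$, equal to $1$ for $x_1\le-1$ and to $2$ for $x_1\ge1$. Then $\int|\nabla g_0|^2d\sigma<\infty$. Let $g_R$ minimize $\int|\nabla g|^2d\sigma$ among functions equal to $g_0$ outside $B_R$. It solves the equation in $B_R$, and $1\le g_R\le2$. On the double cone $\mathcal C=\{|x_1|>|x'|\}$ the density $e^{-V}$ is bounded below. Hardy's inequality along rays therefore gives
\[
\int_{\mathcal C}\frac{|g_R-g_0|^2}{|x|^2}\,dx\le\frac4{(d-2)^2}\int_{\mathcal C}|\nabla(g_R-g_0)|^2dx\le K .
\]
By elliptic estimates, a subsequence of $g_R$ converges locally uniformly to a smooth solution $g$ with $1\le g\le2$ and $\int_{\mathcal C}|g-g_0|^2|x|^{-2}dx<\infty$. The function $|x|^{-2}$ is not integrable at infinity on either half of $\mathcal C$, so $g$ cannot be constant. The intensity of $\nu$ is at most $2$, which gives the bounds stated in (b).
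\end{proof}

\end{document}
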